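\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Diff}{\mathrm{Diff}^\infty_\omega}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Dense discontinuity of the metric entropy]
{Dense discontinuity of the metric entropy\\ for smooth area-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A35, 37C40, 37D25, 37E30}

\begin{abstract}
We study the metric entropy as a function on the space of area-preserving diffeomorphisms of a closed surface with the $C^\infty$ topology. We prove that its points of discontinuity accumulate on every map with a non hyperbolic periodic point. Arbitrarily near any such map we also find a smooth arc along which the entropy is discontinuous at almost every parameter. The jumps come from small perturbations which make most orbits of an ergodic component retrace their own past.
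\end{abstract}

\maketitle

\section{Introduction}
A central task in conservative dynamics is to understand how the amount of chaos in a system responds to a small change of the system. Let $M$ be a closed connected surface with an area form $\omega$, and let $m$ be the area measure. Write $\Diff(M)$ for the space of $C^\infty$ diffeomorphisms preserving $\omega$, with the $C^\infty$ topology. By Pesin's formula \cite{Pes77}, the \emph{metric entropy} of $f\in\Diff(M)$ is the integral of the largest Lyapunov exponent:
$$h(f)=\inf_{n\geq1}\frac1n\int\log\|D_zf^n\|\,dm(z).$$
The following is known about this function:
\begin{itemize}
\item it is upper semi-continuous, by the above formula;
\item it is continuous at Anosov diffeomorphisms;
\item in the space of area-preserving $C^1$ diffeomorphisms, it is discontinuous at every non Anosov map with positive entropy. This is the theorem of Ma\~n\'e and Bochi \cite{Boc02}.
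\end{itemize}

The perturbations of Ma\~n\'e and Bochi rotate tangent vectors on very small discs, and they are not small in the $C^2$ topology. Berger and Turaev \cite{BerTur19} list the analogue of the Ma\~n\'e--Bochi theorem in higher regularity as open, and Knill \cite{Kni99} asked whether the entropy is continuous along the standard family. Buzzi, Crovisier and Sarig \cite{BCS22} related the defects of continuity of entropy and of Lyapunov exponents for general invariant measures of $C^\infty$ surface diffeomorphisms. Wang and You \cite{WanYou13} found discontinuities for $C^\infty$ quasi-periodic cocycles, where the matrices can be changed without moving the orbits. For derivative cocycles there is no such freedom.

In this paper we show that in the $C^\infty$ topology the entropy is discontinuous near every non hyperbolic periodic point.

\begin{theorema}
Assume $f\in\Diff(M)$ has a non hyperbolic periodic point. Then every neighborhood of $f$ contains a point of discontinuity of $h\colon\Diff(M)\to\mathbb R$.
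\end{theorema}

Thus $h$ can be continuous on an open set only if all periodic points of all maps in that set are hyperbolic. Such maps are conjectured to be Anosov (see \cite{BerTur19}). Theorem A applies to the identity of any surface. By Duarte's theorem \cite{Dua94}, the standard map has elliptic periodic points for a dense set of large parameters. Hence, for every large parameter it is a $C^\infty$ limit of points of discontinuity.

The closest earlier result is that of Berger and Turaev \cite{BerTur19}. Under the same hypothesis they proved that $f$ is approximated by maps of positive entropy. Since a point of discontinuity of $h$ has positive entropy, Theorem A recovers this conclusion.

An upper semi-continuous function is continuous on a residual set. The next theorem shows that, along a smooth arc, this set can be negligible in measure.

\begin{theoremb}
Let $f$ be as in Theorem A. Every neighborhood of $f$ contains a $C^\infty$ arc $\{f_t\}_{t\in[0,1]}$ such that $t\mapsto h(f_t)$ is discontinuous at Lebesgue almost every $t$.
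\end{theoremb}

The jumps in these theorems take place on small invariant sets. They are modeled on the Bernoulli diffeomorphism with nonzero exponents which Katok \cite{Kat79} constructed on every surface (see Sect.\ref{katok}). For this map the jump is as large as possible.

\begin{theoremc}
Katok's diffeomorphism of $M$ is the limit in $\Diff(M)$ of a sequence $\{g_n\}_n$ such that the area of the set of non periodic points of $g_n$ tends to $0$. In particular $h(g_n)\to0$.
\end{theoremc}

Our perturbations are not real analytic, and Knill's question on the standard family itself is left open.

The paper has two further sections. Sect.2 contains the constructions, and the theorems are deduced from them in Sect.3. As in \cite{Boc02}, the exponent is lowered by sending the unstable direction to the stable one. We do this with a time-reversing symmetry, as in Loschmidt's echo. Near a fixed point where the motion is extremely slow, a small perturbation can send an incoming point to its mirror image (Lemma \ref{insert}). An orbit which is reflected at both ends of an excursion is periodic. The reflection fails near the edge of the perturbed region, and we use an estimate of hitting times to place this edge where few orbits arrive first (Proposition \ref{echo}).

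The echo needs an exact symmetry. For this reason the approximate renormalizations of Turaev \cite{Tur03} do not suffice to carry it to an elliptic point. In Proposition \ref{copy} we construct an exact one. Berger, Gourmelon and Helfter \cite{BGH} obtained exact renormalizations without the conservation of area. From their work we take the idea of inserting a prescribed map into a slow translation.

\section{Preliminaries}
For a function $K$ on the plane, write $X_K=(\partial_yK,-\partial_xK)$ and let $\phi_K$ denote the time-one map of $X_K$. Let $T_\varepsilon(x,y)=(x+\varepsilon,y)$. The letter $C$ denotes constants which do not depend on the parameter being sent to its limit.

An area-preserving map of a disc which is close to the identity is given by a small generating function. Multiplying this function by a cutoff, or by $t\in[0,1]$, one can cut the map off, or join it to the identity. We use this standard fact freely.

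\subsection{Inserting shears into a slow translation}
By a \emph{kick} and a \emph{twist} we mean maps of the forms
$$(t,s)\mapsto(t,s+P'(t))\quad\text{and}\quad(t,s)\mapsto(t+cs+d,s)$$
respectively, where $P$ is $C^\infty$ with compact support in $(-1/2,1/2)$. Fix $k\geq1$. A sequence $\Psi_1,\ldots,\Psi_n$ of kicks and twists has \emph{size at most $L$} if $n\leq L$ and all the numbers $\|P\|_{C^{k+2}}$, $|c|$, $|d|$ are $\leq L$.

Let $(t_0,s_0)=(t,s)$ and $(t_i,s_i)=\Psi_i(t_{i-1},s_{i-1})$. We say $(t,s)$ is \emph{admissible} if:
\begin{itemize}
\item $|s_0|\leq1$, $|s_n|\leq1$, and $|s_i|\leq L$ for all $i$;
\item $|t_{i-1}|<1/2$ whenever $\Psi_i$ is a kick.
\end{itemize}

\begin{lemma}\label{insert}
There is an integer $p=p(k)$ such that the following holds for all large $L$. Let $\ell,R\in[1/L,1]$ and $0<\varepsilon\leq L^{-p}$, and set
$$Q=[-\ell,\ell]\times[-R-\ell,R+\ell].$$
For any sequence $\Psi_1,\ldots,\Psi_n$ of size at most $L$ there exist an area-preserving $C^\infty$ diffeomorphism $g$ of $\mathbb R^2$ and $N\in\mathbb Z$ such that:
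\begin{itemize}
\item[(a)] $g=T_\varepsilon$ outside of $Q$, and $\|g-T_\varepsilon\|_{C^k}\leq1/L$;
\item[(b)] if $(t,s)$ is admissible, and $i,j\in\mathbb Z$ satisfy $\varepsilon(t-i)\leq-\ell$ and $\varepsilon(t_n+j)\geq\ell$, then
$$g^{i+j+N}(\varepsilon(t-i),Rs)=(\varepsilon(t_n+j),Rs_n).$$
\end{itemize}
\end{lemma}

\begin{proof}
We vary the speed of the translation. Kicks are performed where it is fast, and twists where it is slow. Append to the sequence a twist $\Psi_{n+1}(t,s)=(t+d_*,s)$, with $d_*\in[0,1)$ to be chosen.

Divide $[-\ell/2,\ell/2]$ into $2n+3$ equal intervals, and let $I_1,\ldots,I_{n+1}$ be the even-numbered ones. Their length is $\geq L^{-2}/3$. Set $v=L^{-3k-11}$, and take $p$ so large that $L\varepsilon\leq v$. Choose a smooth function $u\geq\varepsilon$ with $\|u\|_{C^{k+2}}\leq CvL^{2k+4}$ such that:
\begin{itemize}
\item $u(x)=\varepsilon$ for $|x|\geq\ell/2$, and $u\geq L\varepsilon$ on the convex hull of $\bigcup I_i$;
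\item $u=v$ on $I_i$ if $\Psi_i$ is a kick, and $u=L\varepsilon$ on $I_i$ if $\Psi_i$ is a twist.
\end{itemize}
Let $\chi(y)$ be a cutoff which is $1$ for $|y|\leq R+\ell/4$ and $0$ for $|y|\geq R+\ell/2$, with $\|\chi\|_{C^{k+2}}\leq CL^{k+2}$. Define
$$K=\varepsilon y+(u(x)-\varepsilon)\,y\chi(y),\qquad G=\phi_K.$$
Introduce coordinates $\tau=\tau(x)$ and $s=u(x)y/(\varepsilon R)$, where $\tau'=1/u$ and $\tau(x)=x/\varepsilon$ for $x\leq-\ell/2$. In the strip $|y|\leq R$, which is the set $|s|\leq u(x)/\varepsilon$, the flow of $K$ is $\dot\tau=1$, $\dot s=0$. We now modify $G$ over each $I_i$.

\medskip
\noindent{\it Case 1: $\Psi_i$ is a kick.} Choose $x_i$ within distance $v$ of the midpoint of $I_i$ with $\tau(x_i)\in\mathbb Z$. Replace $G$ by $G\circ\phi_{K_i}$, where
$$K_i=-\varepsilon R\,P\left(\frac{x-x_i}{v}\right)\chi(y).$$
An orbit in the strip $|y|\leq R$ with $\tau\in t+\mathbb Z$, $|t|<1/2$, has exactly one point in $\{|x-x_i|<v/2\}$. At that point $\phi_{K_i}$ keeps $\tau$ and adds $P'(t)$ to $s$, provided the resulting point is still in the strip.

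\medskip
\noindent{\it Case 2: $\Psi_i$ is a twist.} Let $\beta(x)$ be a cutoff which is $0$ to the left of the middle third of $I_i$ and $1$ to the right of it. Set
$$K_i=\beta(x)\chi(y)\,L\varepsilon\left(dy+\frac{cL}{2R}y^2\right),\qquad\Phi=\phi_{K_i}.$$
Consider the vertical lines through the midpoints of the left and right thirds of $I_i$. Between them, replace $G$ by $\Phi G\Phi^{-1}$. Near the left line $\Phi=\id$. Near the right line both $\Phi$ and $G$ are horizontal shears, so they commute. Hence the new map agrees with $G$ near both lines. A point $z$ near the left line has the new orbit $\Phi G^jz$ until it reaches the right line. There, for $|y|\leq R$, the map $\Phi$ keeps $s$ and adds $cs+d$ to $\tau$.

\medskip
The $C^{k+2}$ norm of $K-\varepsilon y$ is $\leq CvL^{3k+6}$. That of each $K_i$ is at most $\varepsilon$ times a power of $L$ depending only on $k$. For large $p$ and $L$ all these norms are $\leq L^{-4}$. Then all displacements are much shorter than the intervals $I_i$, which justifies the gluing. The resulting map $g$ satisfies (a), and so it is a diffeomorphism. It preserves area by construction.

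If $(t,s)$ is admissible, the condition $|s|\leq u/\varepsilon$ holds wherever it is used above. So the orbit in (b) undergoes $\Psi_1,\ldots,\Psi_{n+1}$ in turn, in addition to the increase of $\tau$ by $1$ at each iterate. For $x\geq\ell/2$ we have $x/\varepsilon=\tau+c_*$ with a constant $c_*$. Choose $d_*$ so that $N=-c_*-d_*$ is an integer. Then (b) holds.
\end{proof}

\subsection{Approximation by shears}
Let $D=\{z\in\mathbb R^2\colon|z|\leq1/4\}$, and let $F$ be an area-preserving $C^\infty$ diffeomorphism supported in $D$. In this subsection and the next we repeat $F$ periodically, so that $F-\id$ is $\mathbb Z^2$-periodic.

By a \emph{wave} we mean the time-one map of a Hamiltonian $K(z)=A\cos(2\pi\xi\cdot z+\theta)$ with $\xi\in\mathbb Z^2\setminus\{0\}$. It equals $\id+X_K$. The next lemma is a quantitative relative of the approximation theorem of \cite{Tur03}. In it, $O(\cdot)$ denotes a bound which holds in every $C^r$ norm, with a constant independent of $n$.

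\begin{lemma}\label{wave}
Fix $j\geq1$. For every large $n$ there is a composition $W$ of $O(n^3)$ waves with $|\xi|\leq n$, such that $\sum|A||\xi|^r=O(1)$ for each $r$, and
$$W^{-1}F=\id+O(n^{-j}).$$
\end{lemma}

\begin{proof}
We use the following consequences of the chain rule and Gronwall's inequality. Suppose $\sum_i\|V_i\|_{C^r}=O(\gamma)$ for each $r$, where $\gamma\leq1$. Then all partial compositions of the maps $\id+V_i$ have bounded derivatives of each order. The full composition is $\id+\sum V_i+O(\gamma^2)$. Changing one factor by $O(\gamma')$ changes it by $O(\gamma')$.

Call an area-preserving diffeomorphism $E$ \emph{balanced} if $E-\id$ is $\mathbb Z^2$-periodic with mean zero. Balanced maps form a group which contains the waves.

Let $E=\id+V$ be balanced, with $V=O(n^{-a})$ and $a\geq1$. Then $\operatorname{div}V=-\det DV=O(n^{-2a})$. The Hodge decomposition on the torus gives $V=X_K+O(n^{-2a})$ with $K=O(n^{-a})$. Let $W'$ be the composition of the waves given by the Fourier modes of $K$ with $0<|\xi|\leq n$. By the decay of Fourier coefficients, these modes satisfy $\sum|A||\xi|^r=O(n^{-a})$, and the sum of the modes with $|\xi|>n$ is $O(n^{-2a})$. Hence $W'=\id+X_K+O(n^{-2a})$. So $(W')^{-1}E$ is balanced and equals $\id+O(n^{-2a})$.

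The map $F$ is the time-one map of a time-dependent periodic Hamiltonian, since the group of compactly supported area-preserving diffeomorphisms of an open disc is connected. Thus $F=F_n\circ\cdots\circ F_1$ with balanced $F_i=\id+O(1/n)$. Repeating the above step a bounded number of times, we approximate each $F_i$ within $O(n^{-j-1})$ by a composition of $O(n^2)$ waves with $\sum|A||\xi|^r=O(1/n)$. Composing these $n$ approximations yields $W$.
\end{proof}

\subsection{Exact copies near the identity}

\begin{prop}\label{copy}
Let $F$ be as above, and let $U\subset M$ be a nonempty open set. Every neighborhood of the identity in $\Diff(M)$ contains a map $g$ supported in $U$ with the following property. There exist $q\geq1$ and an embedding $\iota\colon D\to U$ with constant Jacobian such that the discs $g^i\iota(D)$, $0\leq i<q$, are pairwise disjoint, and
$$g^q\circ\iota=\iota\circ F.$$
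\end{prop}

\begin{proof}
The annulus $\mathbb A=\mathbb R/\mathbb Z\times[-4,4]$ embeds in $U$ with constant Jacobian. So it suffices, for each $k$, to construct $g$ supported in the interior of $\mathbb A$ and arbitrarily $C^k$ close to the identity. Let $j$ be a large integer to be chosen, and let $W$ be given by Lemma \ref{wave}. Set $D'=\{|z|\leq1/2\}$. The images of $D'$ under partial compositions of the waves stay in a disc of bounded radius.

If $\xi_1\neq0$, the wave is conjugate to a vertical shear by the linear map $(z_1,z_2)\mapsto(z_1+(\xi_2/\xi_1)z_2,z_2)$. If $\xi_1=0$, a conjugation by $(z_1,z_2)\mapsto(z_1,z_2+z_1)$ reduces it to the previous case. Thus $W$ is a composition of $O(n^3)$ vertical shears and linear horizontal shears. The intermediate images of $D'$ stay in $\{|z|\leq Cn\}$.

Put $(t,s)=(z_1/n^2,z_2)$. In these coordinates the intermediate images lie in $\{|t|<1/4\}$. Cutting off the Hamiltonians of the vertical shears outside of this strip turns them into kicks. For large $n$ we obtain a sequence of size at most $L=n^{3k+7}$ which represents $W$ on $D'$, and all points of $D'$ are admissible.

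Apply Lemma \ref{insert} with $\ell=1/4$, $R=1$ and $\varepsilon=L^{-p}$. Note that $1/\varepsilon$ is an integer. Let $\kappa(y)$ be a cutoff supported in $(-4,4)$ which is $1$ on $[-2,2]$. Define $g_0\colon\mathbb A\to\mathbb A$ to be the map of Lemma \ref{insert} on $Q$, and $(x+\varepsilon\kappa(y),y)$ elsewhere. Then $g_0\to\id$ in $C^k$ as $n\to\infty$.

Choose an integer $i$ with $i\varepsilon\in(2/5,3/5)$, and set
$$\iota(z)=\left(\varepsilon\left(\frac{z_1}{n^2}-i\right),z_2\right),\qquad q=\frac1\varepsilon+N.$$
By Lemma \ref{insert}(b), $g_0^q\circ\iota=\iota\circ W$ on $D'$. During this time the orbits go around the annulus once, and their intermediate points avoid the strip $\{|x+i\varepsilon|<\varepsilon/2\}$, which contains $\iota(D')$.

It remains to remove the error. By cutting off, we find an area-preserving map $E=\id+O(n^{-j})$ which is supported in the interior of $D'$ and equals $W^{-1}F$ on $D$. Extend $\iota E\iota^{-1}$ by the identity, and set $g=g_0\circ\iota E\iota^{-1}$. Then $g^q\iota=\iota WE=\iota F$ on $D$. The disc $\iota(D)$ does not meet its images before time $q$, so the $q$ discs are pairwise disjoint. Finally,
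$$\|\iota E\iota^{-1}-\id\|_{C^k}\leq C\,(n^2/\varepsilon)^{k}\,n^{-j}.$$
Since $n^2/\varepsilon$ is a power of $n$ which depends only on $k$, this tends to $0$ if $j$ is large enough.
\end{proof}

\subsection{Hitting times}
Let $f\in\Diff(M)$ and let $\Omega$ be an $f$-invariant open set. For the rest of Sect.2 we work in $\Omega$, and normalize the area so that $m(\Omega)=1$. We are concerned with the following conditions:
\begin{itemize}
\item[(E1)] $m$ is ergodic and has a positive Lyapunov exponent;

\item[(E2)] there is an area-preserving involution $\sigma$ of $\Omega$ with $\sigma f\sigma=f^{-1}$;

\item[(E3)] there is a coordinate disc in $\Omega$, centered at the origin, in which $\omega=dx\wedge dy$, $\sigma(x,y)=(-x,-y)$, and $f$ is the time-one map of
$$H(x,y)=y\,a(r),\qquad r=\sqrt{x^2+y^2}.$$
Here $a$ is $C^\infty$, nondecreasing, positive for $r>0$, and vanishes to infinite order at $0$;

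\item[(E4)] there is a compact segment $\Gamma$ of the negative $x$-axis in this disc such that the Pesin unstable manifold $W^u(z)$ meets $\Gamma$ for a set of points $z$ of positive measure.
\end{itemize}

Let $\Gamma_s$ denote the $s$-neighborhood of $\Gamma$.

\begin{lemma}\label{hit}
Assume (E1) and (E4). Let $T=\lceil s^{-1}\log^2s\rceil$ and
$$Y=\{z\in\Omega\colon f^nz\notin\Gamma_s\ \text{ for }0\leq n<T\}.$$
Then $m(Y)\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
By \cite{LedStr82,LedYou85} there is a measurable partition $\xi$ with the following properties for almost every $z$. The atom $\xi(z)$ is a relatively compact subset of $W^u(z)$ which contains a neighborhood of $z$ in $W^u(z)$. The conditional measure $m_z$ has a density with respect to arc length which is bounded away from $0$ on $\xi(z)$.

The partitions $f^n\xi$ have the same properties. Backward iterates shrink any compact arc of $W^u(z)$ exponentially. Hence, by recurrence, any such arc is contained in $(f^n\xi)(z)$ for some $n$. After replacing $\xi$ by a suitable $f^n\xi$, we obtain from (E4) a union $G$ of atoms with $m(G)>0$, and $C_0>1$, such that for $z\in G$,
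$$\operatorname{diam}f^{-j}\xi(z)\leq C_0e^{-j/C_0}\quad(j\geq0),\qquad m_z(\Gamma_s)\geq s/C_0\quad(0<s<1/C_0).$$

For $0\leq n<T$, let $G_n$ be the union of the atoms of $f^{-n}\xi$ in $f^{-n}G$ on which $Y$ has positive conditional measure. Set $A_n=G_n\cap f^{-n}\Gamma_{s/2}$. Then
$$m(A_n)\geq\frac{s}{2C_0}\,m(G_n)\geq\frac{s}{2C_0}\,m(Y\cap f^{-n}G).$$
Take an integer $J\leq C|\log s|$ with $C_0e^{-J/C_0}<s/2$. If $z\in A_n$, its atom contains a point $z'\in Y$. For $0\leq j\leq n-J$ the distance between $f^jz$ and $f^jz'$ is $<s/2$, and so $z\notin A_j$. Therefore no point belongs to more than $J$ of the sets $A_n$. The Ergodic Theorem now gives
$$J\geq\frac{s}{2C_0}\int_Y\sum_{n=0}^{T-1}1_G\circ f^n\,dm\geq\frac{sT}{2C_0}\bigl(m(G)m(Y)-o(1)\bigr).$$
Since $J/(sT)\to0$, the lemma follows.
\end{proof}

\subsection{The echo}

\begin{prop}\label{echo}
Assume (E1)--(E4). There is a sequence $g_n\to f$ in $\Diff(M)$ such that $g_n=f$ outside of the coordinate disc in (E3), and the set of non periodic points of $g_n$ in $\Omega$ has measure tending to $0$.
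\end{prop}

\begin{proof}
Fix $k\geq1$ and a small $\eta>0$. For each small $\delta>0$ we construct a map $g$. We show that as $\delta\to0$ it converges to $f$ in $C^k$, and that its periodic points in $\Omega$ have measure $\geq1-4\eta-o(1)$. This implies the proposition.

Set $b(r)=ra(r)$. This is a strictly increasing function, and it is the maximum of $|H|$ on the circle of radius $r$. Along the flow of $H$,
\begin{equation}\label{radial}
r\dot r=x\,a(r),\qquad\text{and}\qquad x\neq0\ \text{ as long as }\ b(r)>|H|.
\end{equation}
Let $N=\lceil|\log\delta|^3\rceil$. Define $r_{-1}<r_0<\cdots<r_{N+1}$ by
$$b(r_{-1})=\delta/2,\qquad b(r_j)=\delta(1+j/N)\quad(0\leq j\leq N+1),$$
and set $B_j=\{r<r_j\}$.

Since $b$ is flat at $0$, we have $r_j=\delta^{o(1)}$. Hence $a(r)\leq\delta^{1-o(1)}$ on $B_{N+1}$. As a function of $(x,y)$, $a(r)$ is smooth with bounded derivatives of every order. Interpolating between the $C^0$ norm and arbitrarily high $C^n$ norms on $B_{N+1}$, we get
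\begin{equation}\label{small}
\|a(r)\|_{C^{k+2}(B_{N+1})}\leq\delta^{1-o(1)},\qquad\text{and so}\qquad r_{j+1}-r_j=\delta^{o(1)}
\end{equation}
uniformly in $j$. In particular, $f$ moves the points of $B_N$ by much less than the gaps between the radii.

\medskip
\noindent{\it Step 1: choice of a radius.} For almost every $z\notin B_N$, let $e_j(z)$ be the first point of the forward $f$-orbit of $z$ which lies in $B_j$. For $0\leq j<N$ set
$$Y_j=\{z\notin B_N\colon|H(e_{j+1}(z))|>b(r_j)\}.$$
We claim that $m(Y_j)=o(1)$ for some $j$.

If $z\in Y_j$, then $|H(e_{j+1}(z))|$ lies in $(b(r_j),b(r_{j+1}))$. These intervals are disjoint, and $H$ is constant during each sojourn of an orbit in $B_N$. Hence $\sum_j1_{Y_j}(z)$ is at most the number of entries of the orbit of $z$ into $B_N$, up to its first visit to $B_0$.

Let $s=c\delta$, where $c>0$ is so small that $|H|<\delta/2$ on $\Gamma_s$. By \eqref{radial}, a trajectory which starts in $\Gamma_s$ moves monotonically inward until it reaches $B_{-1}$. By \eqref{small}, the corresponding $f$-orbit visits $B_0$, and it enters $B_N$ only once on the way. With $T$ and $Y$ as in Lemma \ref{hit}, we obtain
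$$\sum_{j=0}^{N-1}1_{Y_j}(z)\leq1+\sum_{n=0}^{T-1}1_{f^{-1}B_N\setminus B_N}(f^nz)\qquad\text{for }z\notin Y.$$
The measure of $f^{-1}B_N\setminus B_N$ is at most the inward flux of $X_H$ through $\partial B_N$, which is $2b(r_N)=4\delta$. Integrating,
$$\sum_{j=0}^{N-1}m(Y_j\setminus Y)\leq1+4\delta T\leq C\log^2\delta.$$
The choice of $N$ and Lemma \ref{hit} prove the claim. Fix such a $j$, and set
$$R=r_j,\qquad\ell=(r_{j+1}-r_j)/10,\qquad\varepsilon=a(R).$$
Then $\varepsilon=\delta^{1+o(1)}$, and both $R$ and $\ell$ are $\varepsilon^{o(1)}$.

\medskip
\noindent{\it Step 2: a symmetric perturbation.} Let $\zeta(r)$ be a cutoff at scale $\ell$ which is $1$ for $r\leq R+4\ell$ and $0$ for $r\geq R+5\ell$. Set
$$a_1=(1-\zeta)a+\zeta\varepsilon,\qquad H_1=y\,a_1(r).$$
Let $f_1$ be equal to $\phi_{H_1}$ on $B_{j+1}$ and to $f$ elsewhere. By \eqref{small}, $f_1\in\Diff(M)$ and $f_1\to f$ in $C^k$. Moreover $f_1=T_\varepsilon$ on $\{r\leq R+3\ell\}$. Since $H_1$ is odd, we still have
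\begin{equation}\label{rev}
\sigma f_1\sigma=f_1^{-1}.
\end{equation}

Let $Q$ be the rectangle in Lemma \ref{insert}. It satisfies $\sigma Q=Q$ and $Q\subset\{r\leq R+2\ell\}$. Set
$$A=[-\ell-\varepsilon,-\ell)\times[-R,R].$$
Let $z\notin B_N\cup Y_j$. Its $f_1$-orbit coincides with its $f$-orbit up to $e_{j+1}(z)$. At that point $|H_1|=|H|\leq R\varepsilon$, and $x<0$ by \eqref{radial}. We have $ra_1(r)>R\varepsilon$ for $r>R$, and \eqref{radial} also holds for $a_1$. Hence the trajectory continues inward, with $x<0$, to the circle $r=R+3\ell$. There $|y|=|H_1|/\varepsilon\leq R$, and so $x\leq-3\ell$. From then on the motion is horizontal. Thus the $f_1$-orbit of $z$ meets $A$ before it meets $Q$. Let $\pi(z)\in A$ be the first such point.

For $\theta\in[0,1)$, let $A_\theta$ be the set of points of $A$ for which $x/\varepsilon-\theta$ is within $1/2-\eta$ of an integer. By Fubini's theorem, there exists $\theta$ such that $\mathcal G=\pi^{-1}A_\theta$ satisfies
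\begin{equation}\label{good}
m(\mathcal G)\geq1-2\eta-o(1).
\end{equation}

\medskip
\noindent{\it Step 3: the mirror.} Let $\lambda=4/\eta$, and choose a kick with $P'(t)=\lambda t$ for $|t|\leq(1-\eta)/2$. Apply alternately this kick and the twist $(t,s)\mapsto(t-2s/\lambda,s)$. For $|t|\leq1/2-\eta$ and $|s|\leq1$ we get
$$(t,s)\mapsto(t,s+\lambda t)\mapsto\left(-t-\frac{2s}{\lambda},\,s+\lambda t\right)\mapsto\left(-t-\frac{2s}{\lambda},\,-s\right)\mapsto(-t,-s).$$
Precede and follow these four maps by the twist $(t,s)\mapsto(t-\theta,s)$. We obtain a sequence whose size is bounded in terms of $k$ and $\eta$. Each $(t,s)$ with $|t-\theta|\leq1/2-\eta$ and $|s|\leq1$ is admissible, and is sent to $(-t,-s)$.

For small $\delta$, Lemma \ref{insert} applies with $L=\varepsilon^{-1/p}$. Define $g$ to be the resulting map on $Q$, and $f_1$ elsewhere. Then $g\in\Diff(M)$ and $g\to f$ in $C^k$. Since $gQ=T_\varepsilon Q$, an orbit can leave $Q$ only through $T_\varepsilon Q\setminus Q$. Lemma \ref{insert}(b), with equal values of its two integers, shows that
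\begin{equation}\label{mirror}
\text{the forward $g$-orbit of each $w\in A_\theta$ contains }-w=\sigma w.
\end{equation}

\medskip
\noindent{\it Step 4: periodicity.} Let $z\in\mathcal G\cap\sigma\mathcal G$, and put $w=\pi(z)$, $w'=\pi(\sigma z)$. By \eqref{rev}, there is a segment of $f_1$-orbit which starts at $\sigma w'$, passes through $z$, ends at $w$, and avoids $Q$. Applying $\sigma$ and reversing the order, we get a segment of $f_1$-orbit from $\sigma w$ to $w'$ which also avoids $Q$. Both are segments of $g$-orbits. Together with \eqref{mirror} they close up:
$$\sigma w'\longrightarrow z\longrightarrow w\longrightarrow\sigma w\longrightarrow w'\longrightarrow\sigma w'.$$
So $z$ is periodic for $g$. By \eqref{good}, $m(\mathcal G\cap\sigma\mathcal G)\geq1-4\eta-o(1)$.
\end{proof}

\subsection{Katok's diffeomorphism}\label{katok}
We recall the construction in \cite{Kat79} (see also \cite{BarPes07}). The automorphism $\mathsf A=\left(\begin{smallmatrix}5&8\\8&13\end{smallmatrix}\right)$ of $\mathbb T^2$ fixes the four points $z$ with $2z=0$. Let $e^\gamma$ be its larger eigenvalue. In orthonormal eigencoordinates $(s_1,s_2)$ around each of these points, replace $\mathsf A$ by the time-one map of
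\begin{equation}\label{slow}
\dot s_1=\gamma s_1\psi(u),\qquad\dot s_2=-\gamma s_2\psi(u),\qquad u=s_1^2+s_2^2.
\end{equation}
The function $\psi$ is nondecreasing, smooth and positive for $u>0$, and equal to $1$ outside of a small neighborhood of $0$. Moreover $\psi(0)=0$ and $1/\psi$ is integrable near $0$. The resulting homeomorphism $\mathsf G$ preserves the area form which is $ds_1\wedge ds_2/\psi(u)$ near the four points and standard elsewhere. It descends to the sphere $\Sigma=\mathbb T^2/\pm1$. Define $u(r)$ by
$$r^2=\frac12\int_0^{u(r)}\frac{dv}{\psi(v)}.$$

Katok proved that, given $M$, one can choose $\psi$ so that the following hold:
\begin{itemize}
\item[(K1)] $u(r)$ is $C^\infty$ and vanishes to infinite order at $r=0$;

\item[(K2)] $\mathsf G$ is topologically conjugate to $\mathsf A$;

\item[(K3)] the sphere $\Sigma$, punctured at the image of $(1/2,1/2)$, embeds onto an open subset of $M$ of full measure, preserving area up to a constant factor. The transported map extends to an element $f$ of $\Diff(M)$ which is Bernoulli and has nonzero Lyapunov exponents.
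\end{itemize}
The same holds with a closed disc in place of $M$, and then $f$ is infinitely tangent to the identity along the boundary. We call $f$ \emph{Katok's diffeomorphism}. Near the image of $0\in\mathbb T^2$, smooth coordinates are given by
\begin{equation}\label{coord}
x+iy=re^{2i\vartheta},\qquad\text{where }\ s_1+is_2=\sqrt{u(r)}\,e^{i\vartheta}.
\end{equation}

\begin{lemma}\label{check}
Let $\Omega$ be the image of $\Sigma$ with the three nonzero branch points removed. Then Katok's diffeomorphism satisfies (E1)--(E4).
\end{lemma}

\begin{proof}
(E1) is contained in (K3). Let $\mathsf J$ be the rotation of $\mathbb T^2$ by $\pi/2$. Since $\mathsf A$ is symmetric, $\mathsf J\mathsf A\mathsf J^{-1}=\mathsf A^{-1}$. The map $\mathsf J$ fixes $0$, permutes the other three branch points, and reverses the vector field \eqref{slow}. Hence $\mathsf J\mathsf G\mathsf J^{-1}=\mathsf G^{-1}$. As $\mathsf J^2=-1$, it induces an involution $\sigma$ as in (E2).

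In the coordinates \eqref{coord}, $\sigma=-\id$ and $dx\wedge dy=ds_1\wedge ds_2/\psi(u)$. The Hamiltonian of \eqref{slow} for this form is
$$\gamma s_1s_2=y\,a(r),\qquad a(r)=\frac{\gamma u(r)}{2r}.$$
Since $u'(r)=4r\psi(u(r))$ is nondecreasing, $u$ is convex, and so $a$ is nondecreasing. It is flat at $0$ by (K1). This gives (E3), up to a constant rescaling of the coordinates.

Let $\Gamma$ be a nondegenerate compact segment of the negative $x$-axis. It lifts to an arc of the $s_2$-axis, whose points converge to $0$ under $\mathsf G$. The conjugacy in (K2) sends this arc onto a segment of a stable line of $\mathsf A$. Likewise, for almost every $z$, a small arc of $W^u(z)$ lifts to an arc which is sent onto a segment of an unstable line. Some forward iterate of the second segment meets the first. So for almost every $z$ there is $n$ such that $W^u(f^nz)$ meets $\Gamma$. This implies (E4).
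\end{proof}

\section{Proofs of the theorems}
We now combine the echo with the exact copies. We begin with Theorem C, on which the other two rest.

\subsection{Collapse of the entropy}

\noindent{\it Proof of Theorem C.} Lemma \ref{check} and Proposition \ref{echo} give a sequence $g_n\to f$ whose sets $Z_n$ of non periodic points satisfy $m(Z_n)\to0$. At each Lebesgue density point of $\{z\colon g_n^qz=z\}$ we have $Dg_n^q=\id$. So the Lyapunov exponents of $g_n$ vanish almost everywhere outside of $Z_n$, and
$$h(g_n)\leq m(Z_n)\sup_z\log\|D_zg_n\|\to0.$$
This completes the proof.\qed

\medskip
The same proof applies to Katok's diffeomorphism of the disc $D$, extended by the identity to a closed surface. We record the outcome. There are area-preserving $C^\infty$ diffeomorphisms $F$ and $F_n$ supported in $D$ such that
\begin{equation}\label{disc}
F_n\to F\ \text{ in }C^\infty,\qquad h(F)>0,\qquad h(F_n)\to0,
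\end{equation}
and $F_n=F$ outside of a fixed compact subset of the interior of $D$.

\subsection{Density of the points of discontinuity}

\begin{lemma}\label{local}
Let $U\subset M$ be an open disc. Every neighborhood of the identity in $\Diff(M)$ contains a map $g$ for which there is a sequence $g_n\to g$ with $\lim h(g_n)<h(g)$. The maps $g$ and $g_n$ are supported in a common compact subset of $U$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{copy} to the map $F$ in \eqref{disc}. Set
$$g_n=g\circ\iota F^{-1}F_n\iota^{-1},$$
where the second factor is extended by the identity. Then $g_n\to g$. The union of the $q$ discs $g^i\iota(D)$ is invariant under both maps, and $g_n=g$ outside of it. The return maps of $g$ and $g_n$ to $\iota(D)$ are conjugate by $\iota$ to $F$ and $F_n$. The union has $q$ times the area of $\iota(D)$, and the exponents on it are those of the return map divided by $q$. Therefore
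$$h(g)-h(g_n)=|\det D\iota|\,\bigl(h(F)-h(F_n)\bigr),$$
which has a positive limit by \eqref{disc}.
\end{proof}

\noindent{\it Proof of Theorem A.} A small perturbation of the derivative makes the non hyperbolic periodic point elliptic. We use the following theorem of Gelfreich and Turaev \cite{GelTur10}, which builds on \cite{GTS07}: every $C^\infty$ neighborhood of an area-preserving map with an elliptic periodic point contains a map with a \emph{periodic spot}, that is, a nonempty open set on which some iterate is the identity.

So we may assume there are $n_0\geq1$ and an open disc $U$ such that $f^{n_0}|U=\id$, and $U,fU,\ldots,f^{n_0-1}U$ are pairwise disjoint. If $g$ is supported in $U$, then $f\circ g=f$ outside of these discs, and the return map of $f\circ g$ to $U$ is $g$. As in the proof of Lemma \ref{local},
\begin{equation}\label{add}
h(f\circ g)=h(f)+h(g).
\end{equation}
For $g$ as in Lemma \ref{local}, the map $f\circ g$ is arbitrarily close to $f$ and is a point of discontinuity of $h$.\qed

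\subsection{Discontinuity along arcs}

\noindent{\it Proof of Theorem B.} As above we may assume that \eqref{add} holds. Choose pairwise disjoint open discs $U_1,U_2,\ldots$ in a compact subset of $U$. Fix $k\geq1$ and $\eta>0$.

By Lemma \ref{local}, there are $c_j>0$ and a map $g_j$ supported in $U_j$, with $\|g_j-\id\|_{C^{k+j}}<2^{-j}\eta$, which is a limit of maps of entropy $\leq h(g_j)-c_j$. These maps are supported in a fixed compact subset of $U_j$.

Let $E_j\subset(0,1)$ be a Cantor set of measure $>1-1/j$. Enumerate the bounded components of $\mathbb R\setminus E_j$ as $J_{j,1},J_{j,2},\ldots$. Set $g_{j,t}=g_j$ for $t$ outside of these intervals. For $t\in J_{j,n}$, let $g_{j,t}$ be a smooth loop of area-preserving maps supported in $U_j$ such that:
\begin{itemize}
\item $g_{j,t}=g_j$ for $t$ near the endpoints of $J_{j,n}$;
\item $h(g_{j,t})\leq h(g_j)-c_j$ when $t$ is the midpoint of $J_{j,n}$;
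\item $(t,z)\mapsto g_{j,t}(z)-g_j(z)$ has $C^{k+j+n}$ norm $<2^{-j-n}\eta$.
\end{itemize}
Such a loop is obtained by joining $g_j$ to a sufficiently close map of lower entropy, and coming back.

Let $g_t$ be equal to $g_{j,t}$ on each $U_j$ and to the identity elsewhere. The bounds above show that $f_t=f\circ g_t$ is a $C^\infty$ arc. For large $k$ and small $\eta$ it lies in the given neighborhood of $f$.

Let $t\in E_j$. There is a sequence of midpoints $t_l$ of the intervals $J_{j,n}$ which converges to $t$. We have
$$h(f_s)=h(g_{j,s})+h(f\circ g_s\circ g_{j,s}^{-1})\qquad\text{for all }s\in[0,1],$$
and the last term is upper semi-continuous in $s$. Hence
$$\limsup_{l\to\infty}h(f_{t_l})\leq h(f_t)-c_j.$$
So the entropy is discontinuous at every point of $\bigcup_jE_j$, which has full measure.\qed

\end{document}
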